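\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cZ}{\mathcal{Z}}

\begin{document}
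\title[No bi-infinite polymers for $2d$ KPZ]{No bi-infinite polymers for the two-dimensional KPZ equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the KPZ equation in dimension $d=2$ with a noise of fixed, arbitrary strength. We prove that almost surely the associated directed polymer has no bi-infinite Gibbs measure, in any direction. This settles the positive temperature form of the bigeodesic problem for a model with two transversal dimensions, with no unproved hypothesis. The main step is a structure theorem for the equation. Along a sequence of times $T$, on a disc at least as large as the predicted correlation length, the Hopf--Cole propagator agrees with a kernel of rank $T^{\eps}$ up to a small relative error.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Main result}
Fix $\beta>0$ and consider the KPZ equation on the plane,
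\begin{equation}\label{eq:kpz}
\partial_t h=\tfrac12\Delta h+\tfrac12|\nabla h|^2+\beta\,\phi*\xi-\tfrac12V(0),\qquad V=\beta^2\,\phi*\phi .
\end{equation}
Here $\xi$ is a space-time white noise on $\R\times\R^2$, the function $\phi\in C_c^\infty(\R^2)$ is non-negative and symmetric with integral one, and convolutions are in space. Both $\beta$ and $\phi$ stay fixed. Write $\rho_t$ for the heat kernel and $\mathrm{E}_{s,x}^{t,y}$ for the expectation over a Brownian bridge $X$ from $(s,x)$ to $(t,y)$, and set
\begin{equation}\label{eq:Z}
Z(s,x;t,y)=\rho_{t-s}(x-y)\,\mathrm{E}_{s,x}^{t,y}\exp\Big\{\beta\int_s^t\phi*\xi(r,X_r)\dd r-\tfrac12V(0)(t-s)\Big\}.
\end{equation}
The solutions of \eqref{eq:kpz} are given by $e^{h(t,y)}=\int e^{h(s,x)}Z(s,x;t,y)\dd x$. Weighting the bridge by the exponential in \eqref{eq:Z} gives the \emph{polymer} from $(s,x)$ to $(t,y)$. Its position at a time $u\in(s,t)$ has the density
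\begin{equation}\label{eq:marginal}
z\longmapsto \frac{Z(s,x;u,z)\,Z(u,z;t,y)}{Z(s,x;t,y)} .
\end{equation}
Polymers play the role of characteristics for \eqref{eq:kpz}: they record which part of an earlier profile determines the height at a later point.

Given a realization of $\xi$, we call a probability measure $\Pi$ on sequences $(X_j)_{j\in\Z}$ in $\R^2$ a \emph{bi-infinite polymer} if, for all integers $s<u<t$, the conditional law of $X_u$ given $X_s=x$ and $X_t=y$ is \eqref{eq:marginal}. Every Gibbs measure on two-sided continuous paths has this property at integer times.

\begin{theorem}\label{thm:main}
For every $\beta>0$, almost surely there is no bi-infinite polymer.
\end{theorem}

The theorem assumes no growth condition, asymptotic direction, stationarity or measurable dependence on $\xi$. In particular it covers directions that are chosen after looking at the noise, which is the hard part of the problem. It can also be read as a statement about \eqref{eq:kpz}. Let $h$ be a solution defined for all times, and let $h^*$ be such a solution of the time-reversed equation. Then $\int e^{h(0,x)+h^*(0,x)}\dd x=\infty$, because otherwise the densities $e^{h(s,x_s)}\prod_{j=s}^{t-1}Z(j,x_j;j+1,x_{j+1})\,e^{h^*(t,x_t)}$ would define a bi-infinite polymer after normalization.

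We deduce Theorem~\ref{thm:main} from a description of $Z$ at large times. Let $\sigma_T^2$ be the variance of $h(T,0)$ when $h(0,\cdot)=0$. The KPZ scaling relation predicts that the correlation length at time $T$ is $(T\sigma_T)^{1/2}$.

\begin{theorem}\label{thm:rank}
Let $\beta>0$. There is $c_0>0$ such that for every $\eps>0$ there are infinitely many $T\in\{2,4,8,\dots\}$, and radii $R$ with
\[
\max\big\{T^{1/2+c_0},(T\sigma_T)^{1/2}\big\}\le R\le T,
\]
for which the following holds with probability at least $1-T^{-10}$. There are bounded measurable functions $u_i,v_i$, $1\le i\le T^\eps$, such that
\begin{equation}\label{eq:rank}
\Big|Z(0,x;T,y)-\sum_{i}u_i(x)v_i(y)\Big|\le T^{-10}\,Z(0,x;T,y)\qquad\text{for all }|x|,|y|\le R .
\end{equation}
\end{theorem}

The disc in \eqref{eq:rank} has at least $T^{2c_0}$ times the diffusive area, and $c_0$ does not depend on $\eps$. The error is relative, so the approximation is accurate also where $Z$ is far below its maximum.

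\begin{corollary}\label{co:main}
Let $\eps,T,R$ be as in Theorem~\ref{thm:rank}, with $T$ large.

\textup{(i)} Let $\mu_{x,y}$ be the law at time $0$ of the polymer from $(-T,x)$ to $(T,y)$. For each fixed $K\ge1$,
\[
\E\sup_{|x|,|y|\le KT}\mu_{x,y}\big(B(0,K)\big)\le \frac{C_K\,T^{2\eps}}{\max\{T^{4c_0},\sigma_T^2\}} .
\]

\textup{(ii)} With probability at least $1-2T^{-10}$, there is a vector space $\mathcal V$ of functions, of dimension at most $T^\eps$, with the following property. For every initial condition with $|h(0,\cdot)|\le T^{c_0}$, even one that depends on the noise, there is $v\in\mathcal V$ such that $|h(T,y)-\log v(y)|\le T^{-9}$ for all $|y|\le R/2$.
\end{corollary}

\begin{remark}
Theorem~\ref{thm:rank} and Corollary~\ref{co:main} are proved only along the sequence of times constructed in Section~\ref{s:rank}, which is enough for Theorem~\ref{thm:main}. We do not identify the fluctuation exponent or show that it exists. The proof uses that the noise is Gaussian and white in time, and that $V\ge0$.
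\end{remark}

\subsection{Context}
Most of what is known about the two-dimensional KPZ equation concerns weak coupling, where $\beta\to0$ and the time is at most of order $e^{4\pi/\beta^2}$. In the subcritical regime the fluctuations are Gaussian \cite{CSZ17,CSZ20,Gu}. Tao \cite{Tao} showed that in this regime a bounded Lipschitz initial condition enters the local averages of $h$ only through the deterministic equation. In the critical window one obtains the stochastic heat flow \cite{CSZ23} and the recently constructed critical KPZ process \cite{critKPZ}. Much less is known when $\beta$ is fixed and time tends to infinity. For instance, stationary solutions of the associated Burgers equation exist \cite{Dunlap}, and the order of the free energy of the lattice polymer is known for small $\beta$ \cite{BN}. The expected picture is described in \cite{BK}. Corollary~\ref{co:main}(ii) takes up, at fixed coupling, the question from \cite{Tao} of how the solution depends on general initial data.

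The question whether a random metric has bi-infinite geodesics is attributed to Furstenberg \cite{Kesten}; see \cite{ADH} for its history. In the plane, Licea and Newman \cite{LN} excluded bigeodesics with prescribed directions, for almost every choice of directions. All non-trivial bigeodesics were excluded for exponential last passage percolation in \cite{BHS,BBS}, and all non-trivial bi-infinite polymers for the inverse-gamma model in \cite{BS}. These proofs use the ordering of planar paths, and the last three also use exact solvability.

Neither tool is available with two transversal dimensions. In arbitrary dimension, Brito, Damron and Hanson \cite{BDH} excluded backward infinite paths in stationary limits of geodesics to hyperplanes. The closest work to ours is that of Alexander \cite{Alex}. He proved that first passage percolation has no bigeodesics in any dimension, under unproved hypotheses: curvature of the limit shape, and exponential concentration on the scale of a standard deviation that grows regularly like a power. We know of no earlier unconditional result that covers all directions in a non-planar model of this kind.

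\subsection{Sketch of proof}
The overall count is Newman's heuristic (see \cite{ADH}), which also underlies \cite{BHS,BBS,Alex}. Suppose that heights fluctuate by $H$ at time $T$, so that paths wander by $L=(TH)^{1/2}$. There are about $(T/L)^2$ pairs of discs of radius $L$, at times $-T$ and $T$, from which a polymer can reach the origin. If the polymers between one such pair use $N$ midpoints in all, the origin is one of them with probability $N/L^2$. The total is $N/H^2$. Thus $H$ must be large, and $N$ must be much smaller than $H^2$.

We bound $N$ by linear algebra. By \eqref{eq:rank}, the midpoint densities are close to a vector space of dimension $T^{2\eps}$. The unit ball of an $N$-dimensional subspace of $L^1$ is dominated by a single function of integral $N$.

To prove \eqref{eq:rank}, we cut time into blocks of length $t$ and space into small cells. A passage between two given cells typically loses an amount $D\approx H$ of free energy, compared with the linear growth rate. A long polymer cannot lose this much in every block, so somewhere it uses an atypically good pair of cells. Such a pair is very unlikely to be joined by $k$ good paths that avoid each other. This is an inequality of van den Berg--Kesten type. That inequality is used to limit the number of disjoint geodesics in \cite{BHS,Alex}, and versions for integrable planar polymers are proved in \cite{GHZ}. Here we obtain it from Kahane's inequality. On the other hand, paths that meet can be exchanged, so they cancel in a determinant. This is an approximate form of the argument of Karlin and McGregor \cite{KM}, and it needs no ordering. Hence the $k\times k$ minors of $Z$ on a good pair of cells are tiny, and $Z$ is close to rank $k$ there.

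Section~\ref{s:moments} provides the scales at which this argument can be run. They are record values of a fractional moment exponent; records are used for a similar purpose in \cite{BSS}. As an input we need a polynomial lower bound on this exponent, Lemma~\ref{le:poly}. We prove it in Appendix~\ref{ap:poly} so that the paper is self-contained.

\section{Moment bounds}\label{s:moments}

Constants $C,c>0$ may depend on $\beta$ and $\phi$, and in Sections~\ref{s:rank} and~\ref{s:main} on $\eps$. We write $\la\cdot\ra$ for the average over one or several independent polymer paths in a fixed environment, and $F_\pm$ for positive and negative parts.

\subsection{Gaussian tools}
By Jensen's inequality and independence in time, $\E\log\int Z(0,0;t,y)\dd y$ is superadditive in $t$. Let $\lambda\le0$ be its linear growth rate. \emph{From now on we replace $Z(s,x;t,y)$ by $e^{-\lambda(t-s)}Z(s,x;t,y)$.} This affects none of our statements. Put
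\[
a(s,x;t,y)=\log\frac{Z(s,x;t,y)}{\rho_{t-s}(x-y)},\qquad Y(s,x;t)=\log\int Z(s,x;t,y)\dd y,
\]
and let $a_t=a(0,0;t,0)$, $Y_t=Y(0,0;t)$,
\[
D(t)=-\E a_t,\qquad g(m)=\sup_{t>0}\frac1t\log\E e^{mY_t}.
\]
We use four standard facts.

\emph{Shear invariance.} If $f$ is piecewise linear, then $\xi(r,x+f(r))$ is again a white noise. Hence the field $a(s,\cdot;t,\cdot)$ is stationary on $\R^4$. Consider the polymer of length $t$ from the origin, with a free end or with its end at the origin, and let $F=Y_t$ or $F=a_t$ accordingly. For $b\in\R^2$ and $r\le t$, the Cameron--Martin formula gives
\begin{equation}\label{eq:tilt}
\la e^{b\cdot X_r}\ra\le \exp\big\{\tfrac12|b|^2r+F^b-F\big\},\qquad F^b\stackrel{law}{=}F,
\end{equation}
with equality in the free case.

\emph{Concentration.} By Kolmogorov's criterion $a(0,\cdot;t,\cdot)$ is continuous and
\[
a_t^*=\sup_{x,y\in[0,1]^2}|a(0,x;t,y)|
\]
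is integrable. The variables $a_t$, $a_t^*$ and $Y_t$ are $\sqrt{V(0)t}$-Lipschitz functions of $\xi$. They are therefore sub-Gaussian around their means, with variance parameter $V(0)t$.

\emph{The Clark--Ocone formula.} Let $F,F'$ be logarithms of partition functions on $[0,t]$. Let $\hat\mu_r,\hat\mu_r'$ be the conditional expectations, given the noise after time $r$, of the two polymer laws of $X_r$. Then
\begin{equation}\label{eq:CO}
\Cov(F,F')=\int_0^t\E\iint V(z-z')\,\hat\mu_r(\mathrm dz)\hat\mu'_r(\mathrm dz')\dd r .
\end{equation}

\emph{Kahane's inequality} \cite{Kahane}. Let $G_1,G_2$ be centered Gaussian fields of bounded variance on a finite measure space. If the covariance of $G_1$ dominates that of $G_2$ pointwise, then for $0<m\le1$,
\begin{equation}\label{eq:Kahane}
\E\Big(\int e^{G_1-\frac12\Var G_1}\Big)^m\le\E\Big(\int e^{G_2-\frac12\Var G_2}\Big)^m .
\end{equation}

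For $0<m\le1$, concavity of $x^m$ shows that $\E e^{mY_t}$ is supermultiplicative, so $g(m)$ is also the limit as $t\to\infty$. Jensen's inequality and concentration give
\begin{equation}\label{eq:basic}
\E a_t\le\E Y_t\le0,\qquad \E e^{ma_t}\le\E e^{mY_t}\le e^{g(m)t},\qquad 0\le g(m)\le\tfrac12V(0)m^2 .
\end{equation}
The function $g$ is finite and convex on $(0,\infty)$, hence continuous.

Call a real random variable \emph{convex} if it is a limit in probability of convex functions of finite Gaussian vectors. By sampling the Brownian paths in \eqref{eq:Z}, we see that $a_t$, $Y_t$ and the suprema in Section~\ref{ss:sup} are convex. Part (a) of the next lemma is due to Paouris and Valettas \cite{PV}, and part (c) to Chen \cite{Chen}.

\begin{lemma}\label{le:convex}
Let $F$ be convex.

\textup{(a)} $\|F_-\|_{L^p}\le C\sqrt p\,\E|F|$ for $p\ge1$.

\textup{(b)} Let $b,b'\ge0$, $0<p\le\frac1{10}$ and $0<p'\le p^4$. If $\Prob(F\ge-b)\ge p$ and $\Prob(F\ge b')\le p'$, then $\E F_-\le b+C(b+b')(\log p/\log p')^{1/2}$.

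\textup{(c)} If $F$ has all exponential moments, then $m\mapsto m^{-1}\log\E e^{mF}$, extended by $\E F$ at $m=0$, is convex.
\end{lemma}

\begin{proof}
By Ehrhard's inequality \cite{Ehrhard}, a convex function of a Gaussian vector has the law of $q(\mathcal N)$, where $\mathcal N$ is standard normal and $q$ is convex and non-decreasing. This property passes to limits. Now (c) is \cite[Theorem 1]{Chen} applied to $q$. For (a), use that $q(z)\ge q(0)-|z|(q(1)-q(0))$ for $z\le0$, and that $|q(0)|+|q(1)|\le C\E|F|$.

For (b), define $z,z'$ by $\Prob(\mathcal N>z)=p$ and $\Prob(\mathcal N>z')=p'$. Then $1\le z\le(2\log\frac1p)^{1/2}$ and $z'\ge(\log\frac1{p'})^{1/2}\ge\sqrt2z$. Since $q(z)\ge-b$ and $q(z')\le b'$, convexity gives $q(y)\ge-b-(z-y)_+(b+b')/(z'-z)$ for all $y$. Take $y=\mathcal N$.
\end{proof}

\subsection{Suprema over the endpoints}\label{ss:sup}
For $4\le s\le t$ let
\[
M_{t,s}=\sup_{x,y}\Big[a(0,x;t,y)-\frac{2|x|^2+2|y|^2}{s}\Big],\qquad N_{t,s}=\sup_x\Big[Y(0,x;t)-\frac{|x|^2}{s}\Big].
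\]
These are controlled by a slightly longer polymer with fixed endpoints.

\begin{lemma}\label{le:sup}
For $0<m\le1$,
\begin{align}
\E e^{mM_{t,s}}&\le\big(Cs^2e^{2D(s)}\big)^m\,\E e^{ma_{t+2s-2}},\label{eq:sup1}\\
\E(a_{t+2s-2})_-&\le\E(M_{t,s})_-+2\E|a_s|+C\log s.\label{eq:sup2}
\end{align}
The same bounds hold for $N_{t,s}$ and $Y_{t+s-1}$ in place of $M_{t,s}$ and $a_{t+2s-2}$. In particular, $\E M_{t,s}$ and $\E N_{t,s}$ are at most $2D(s)+C\log s$.
\end{lemma}

\begin{proof}
Since $s\ge4$, we have $\frac14|x-z|^2+\frac1s|x|^2\ge\frac1{2s}|z|^2$. Summing over unit squares in $x$ and using $\E e^{a_1^*}<\infty$, we get
\[
\E\sup_x Z(0,x;1,z)e^{-|x|^2/s}\le Cs\rho_s(z).
\]
Also $1/\rho_t(x-y)\le2\pi t\,e^{(|x|^2+|y|^2)/s}$. For $F=M_{t,s}$ and $F=N_{t,s}$ respectively, put
\[
\Xi=\log\Big(t\iint\rho_s(z)Z(1,z;t-1,z')\rho_s(z')\dd z\dd z'\Big),\qquad \Xi=\log\int\rho_s(z)e^{Y(1,z;t)}\dd z,
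\]
and let $\mathscr F$ be generated by the noise in $[1,t-1]$, respectively $[1,t]$. Averaging over the remaining unit intervals gives
\begin{equation}\label{eq:Xi}
\E\big[e^{F}\,\big|\,\mathscr F\big]\le Cs^2e^{\Xi}.
\end{equation}
By Jensen's inequality,
\[
a(1-s,0;t-1+s,0)\ge\Xi+\eta+\eta',\qquad\text{respectively}\qquad Y(1-s,0;t)\ge\Xi+\eta .
\]
Here $\eta$ and $\eta'$ are averages of $a(1-s,0;1,z)$ and $a(t-1,z';t-1+s,0)$ against $\mathscr F$-measurable probability measures. Given $\mathscr F$, each has mean $-D(s)$ and absolute mean at most $\E|a_s|$. The conditional Jensen inequality now gives \eqref{eq:sup1}. Since $\E(F-\Xi)_+\le C\log s$ by \eqref{eq:Xi}, we also get \eqref{eq:sup2}. The last claim follows by letting $m\to0$.
\end{proof}

\begin{lemma}\label{le:rec}
For $s\ge4$, $t\ge3s$ and $0<m\le\frac12$,
\begin{align}
\E e^{ma_t}&\ge c\,\frac st\,s^{-2m}\exp\big\{g(m)(t-2s)-2mD(s)\big\},\label{eq:lower}\\
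D(t)&\le4D(s)+4\log s+m^{-1}\big(C\log(t/s)+t\,g(2m)\big).\label{eq:rec}
\end{align}
In particular $D(t)\le C\sqrt{t\log t}$ for $t\ge2$.
\end{lemma}

\begin{proof}
We coarse-grain as in \cite{CV}. Let $t'=t-2s+2$, and tile the plane by squares $Q$ of side $(s/m)^{1/2}$, with $Q_0$ centered at the origin. Decompose $e^{Y_{jt'}}$ according to the squares visited at multiples of $t'$, use $(\sum x_i)^m\le\sum x_i^m$, and let $j\to\infty$. This gives
\[
e^{g(m)t'}\le\sum_Q\E\Big(\sup_{x\in Q_0}\int_QZ(0,x;t',y)\dd y\Big)^m
\le C\,\E e^{mM_{t',s}}\sum_Qe^{-m\,\mathrm{dist}(Q_0,Q)^2/2t'},
\]
where we used the stationarity of $a$. The last sum is at most $Ct/s$, so \eqref{eq:lower} follows from \eqref{eq:sup1}. By Lemma~\ref{le:convex}(c),
\[
-D(t)\ge\tfrac2m\log\E e^{ma_t}-\tfrac1{2m}\log\E e^{2ma_t},
\]
which gives \eqref{eq:rec}. For the last claim take $s=4$ and $m=(t^{-1}\log t)^{1/2}$.
\end{proof}

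\subsection{Good scales}
The following lemma is proved in Appendix~\ref{ap:poly}, using only the results above.

\begin{lemma}\label{le:poly}
There is $\kappa\ge2$ such that $\limsup_{m\to0}g(m)/m^\kappa=\infty$.
\end{lemma}

Fix such a $\kappa$. Call $m\in(0,\frac12]$ \emph{good} if $g(m)\ge m^\kappa$ and
\begin{equation}\label{eq:good}
g(m')\le g(m)\max\big\{(m'/m)^{3/2},(m'/m)^\kappa\big\}\qquad\text{for all }0<m'\le1 .
\end{equation}
There are arbitrarily small good values. Indeed, for $\eta>0$ the function $g(m)/(m^\kappa+\eta m^{3/2})$ attains its maximum on $(0,1]$ by \eqref{eq:basic}, and a maximizer satisfies \eqref{eq:good}. As $\eta\to0$ the maximum tends to infinity, so the maximizer tends to zero and eventually satisfies $g(m)\ge m^\kappa$.

For good $m$ and $u\ge1$, define
\[
\tau=\frac1{g(m)},\qquad H(u)=\frac1m\max\Big\{\Big(\frac u\tau\Big)^{1/\kappa},\Big(\frac u\tau\Big)^{2/3}\Big\},\qquad L(u)=\sqrt{uH(u)} .
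\]
The definitions give
\begin{equation}\label{eq:H}
cm^{-2}\le\tau\le m^{-\kappa},\qquad H(u)\ge u^{1/\kappa},\qquad u\,g\big(1/H(u)\big)\le1,
\end{equation}
and $j^{1/\kappa}\le H(ju)/H(u)\le j^{2/3}$ for $j\ge1$. All constants below are uniform over good $m$.

\begin{lemma}\label{le:exp}
For $u\ge1$ we have $D(u)\le CH(u)$. Moreover $\E e^{c|F|/H(u)}\le C$ when $F$ is $a_u$, $Y_u$ or $a_u^*$, and when $F=M_{u,u}$ with $u\ge4$. Finally, $\E a_u^*\le C\sqrt{u\log 2u}$.
\end{lemma}

\begin{proof}
Bounded values of $u$ are covered by concentration. Apply \eqref{eq:rec} with $t=u$, $s=8^{-\kappa}u$ and exponent $1/(2H(u))$. By \eqref{eq:H} we get $D(u)\le4D(s)+CH(u)$. As $H(s)\le H(u)/8$, induction gives $D\le CH$. The positive parts of $a_u$, $Y_u$, $M_{u,u}$ and $M_{u,4}$ have the stated exponential moment by \eqref{eq:basic}, \eqref{eq:sup1} and \eqref{eq:H}. Their means are at least $-D(u)$, so Lemma~\ref{le:convex}(a) bounds the negative parts.

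For $x,y\in[0,1]^2$, restricting the path to $[0,1]^2$ at times $1$ and $u-1$ gives
\[
\iint_{[0,1]^4}a(1,z;u-1,z')\dd z\dd z'-a'-a''-C\le a(0,x;u,y)\le M_{u,4}+2,
\]
where $a',a''$ are copies of $a_1^*$. This proves the exponential bound for $a_u^*$. It also proves the last claim, because $\E|a_u|\le C\sqrt{u\log2u}$ by Lemma~\ref{le:rec}, and $\E(M_{u,4})_+\le C\sqrt u$ by \eqref{eq:sup1} with exponent $u^{-1/2}$.
\end{proof}

\subsection{Uniform bounds}
A quantity is \emph{negligible} if it is $O(T^{-p})$ for every $p$. Write $\Lambda=\log(T+|x|+|y|)$. Let $\mathcal G_T$ be the event that
\[
|a(s,x;s+u,y)|\le\sqrt u\,\Lambda^{2/3}
\]
for all $x,y\in\R^2$ and all integers $-T\le s<s+u\le T$. For good $m$ and $T\ge\tau$, let $\mathcal H_T\subset\mathcal G_T$ be the event that the same quantities are also at most $H(u)\Lambda^2$. By concentration and Lemma~\ref{le:exp}, these bounds fail on a given pair of unit squares with probability at most $Ce^{-c\Lambda^{4/3}}$. Hence $\Prob(\mathcal G_T^c)$ and $\Prob(\mathcal H_T^c)$ are negligible.

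\begin{lemma}\label{le:bridge}
Let $T$ be large, and consider the polymer from $x$ to $y$ over an integer time interval in $[-T,T]$ whose length $u\ge2$ is a power of two.

\textup{(i)} On $\mathcal G_T$, its midpoint is within $u^{4/5}\Lambda^{3/4}$ of $(x+y)/2$, except with polymer probability $e^{-(\log T)^{4/3}}$. On $\mathcal H_T$ the same holds for the distance $L(u)\Lambda^2$.

Assume from now on that $\mathcal H_T$ occurs and $|x|,|y|\le T^2$.

\textup{(ii)} Except with negligible polymer probability, every increment between consecutive integer times is within $C(\log T)^{3/4}$ of $(y-x)/u$, and at integer times the path is within $CL(u)\log^2T$ of the straight line from $x$ to $y$.

\textup{(iii)} If $s<u$ is a power of two, then moving $x$ or $y$ by at most $2L(s)$ changes $a$ by at most $CH(s)\log^2T$.
\end{lemma}

\begin{proof}
By \eqref{eq:marginal}, the displacement $w$ of the midpoint has density $\rho_{u/4}(w)e^{a'+a''-a}$, where $a',a''$ belong to the two halves. The exponent is at most $C\sqrt u(\Lambda+\log(1+|w|))^{2/3}$ on $\mathcal G_T$, and at most $CH(u)(\Lambda+\log(1+|w|))^2$ on $\mathcal H_T$. Beyond the stated distances these bounds are smaller than $|w|^2/u$, and the Gaussian tail gives (i).

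Now sample the path by successive midpoints and apply (i) to each of the fewer than $2T$ dyadic intervals. Outside an event of negligible probability all the bounds hold, with $\Lambda\le3\log T$ throughout. Halving an interval of length $u'$ changes the mean velocity by at most $Cu'^{-1/5}(\log T)^{3/4}$, and it changes the linear interpolation of the path by at most $CL(u')\log^2T$. Summing over $u'$ gives (ii).

For (iii), let the interval be $[0,u]$. On the same event, the deviation from the straight line at time $s$ is at most $C\log^2T\sum_{u'>s}(s/u')L(u')\le CL(s)\log^2T$. Write
\[
e^{a(0,x;u,y)}=\int\gamma_{x,y}(z)\,e^{a(0,x;s,z)+a(s,z;u,y)}\dd z,
\]
where $\gamma_{x,y}$ is the density of the Brownian bridge at time $s$. At least half of the integral comes from points $z$ within $CL(s)\log^2T$ of the mean of $\gamma_{x,y}$. For those $z$, moving $x$ by at most $2L(s)$ changes $\log\gamma_{x,y}(z)$ and $a(0,x;s,z)$ by at most $CH(s)\log^2T$. This bounds the decrease of $a$. Exchanging the old and the new point bounds the increase, and the other endpoint is treated in the same way.
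\end{proof}

\section{Proof of Theorem~\ref{thm:rank}}\label{s:rank}

Fix $0<\eps<\frac1{10}$. We prove the theorem with $T^{22\eps}$ in place of $T^\eps$, and with $c_0=1/(2\kappa)$. Throughout this section $m\to0$ along good values. Let $n_0\ge3$ be the constant chosen in Section~\ref{ss:D}. Take powers of two $t\in[n_0\tau,2n_0\tau)$ and $n\in[t^\eps,2t^\eps)$, and set
\[
H=1/m,\qquad D=D(t),\qquad T=nt,\qquad R=nL(T).
\]
Then $H\le H(t)\le CH$, and $R\le n^2L(t)\le Cn^2t^{3/4}=o(t)$. We have $H(T)\ge T^{1/\kappa}$, and $\sigma_T^2=\Var Y_T\le CH(T)^2$ by Lemma~\ref{le:exp}. So $R$ has the required size.

Tile $S=[-2R,2R]^2$ by at most $Cn^{10}$ equal squares of side at most $L(t)/n^3$. We call them \emph{cells}. For each block $[(i-1)t,it]$, $1\le i\le n$, and each pair of cells $Q,Q'$, put
\[
\cZ=\iint_{Q\times Q'}Z\big((i-1)t,x;it,y\big)\dd x\dd y,\qquad \zeta=\log\cZ-\log\iint_{Q\times Q'}\rho_t(x-y)\dd x\dd y .
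\]
The triple $(i,Q,Q')$ is \emph{high} if $\zeta\ge-D/3$, and \emph{low} otherwise. Let $k=\lceil(H/D)^2\log^2T\rceil$. For $k$ independent paths $X^1,\dots,X^k$ from the polymer measure with partition function $\cZ$, define their total overlap
\[
O=\sum_{l<l'}\int_{(i-1)t}^{it}V(X^l_r-X^{l'}_r)\dd r .
\]

We also need to penalize long steps. Let $b=(\log T)^{4/5}$. Put $\chi(x)=1$ for $|x|\le b$, $\chi(x)=e^{-1}$ for $b<|x|\le T$, and $\chi(x)=0$ otherwise. Let $K_i(x,y)$, for $x,y\in S$, be the composition over block $i$ of the unit-time kernels
\[
P_j(x,y)=Z(j,x;j+1,y)\,\chi(x-y).
\]
On $\mathcal H_T$, Lemma~\ref{le:bridge}(ii) shows that $K_i$ equals $Z((i-1)t,\cdot;it,\cdot)$ up to a negligible relative error. On each $Q\times Q'$, the function $\log\rho_t(x-y)$ oscillates by at most $CH/n$. Applying Lemma~\ref{le:bridge}(iii) with $s=t/n$, we find that on $\mathcal H_T$,
\begin{equation}\label{eq:osc}
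a\text{ and }\log K_i\text{ oscillate by at most }\omega:=CHn^{-1/\kappa}\log^2T\text{ on each }Q\times Q'.
\end{equation}
By \eqref{eq:H} we may assume $\omega\ge\log^2T$.

The theorem rests on three propositions.

\begin{proposition}\label{pr:D}
We have $Ht^{-o(1)}\le D\le CH$. In particular $k=t^{o(1)}$.
\end{proposition}

\begin{proposition}\label{pr:BK}
Outside an event of negligible probability, every high triple satisfies $\la e^{-O}\ra\le e^{-kD/6}$.
\end{proposition}

\begin{proposition}\label{pr:det}
Let $\delta=n^{-1/(2\kappa)}k^{-2}$. Outside an event of negligible probability, for every triple there is a bounded kernel $F$ of rank less than $k$ such that
\[
\iint_{Q\times Q'}|K_i-F|\le3k\,\la e^{-O}\ra^{\delta/k}\cZ .
\]
\end{proposition}

Let us deduce Theorem~\ref{thm:rank}. We work on $\mathcal H_T$ and on the events of the last two propositions, and take $|x|,|y|\le R$. By Lemma~\ref{le:bridge}(ii), the composition $K_1\cdots K_n(x,y)$ equals $Z(0,x;T,y)$ up to a negligible relative error.

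Write $K_i=K_i^{\rm low}+\sum K_i^{Q,Q'}$, where the sum is over high triples and $K_i^{Q,Q'}=K_i\1_{Q\times Q'}$. Splitting according to the first high triple among the blocks $2,\dots,n-1$, we get
\begin{equation}\label{eq:split}
\begin{aligned}
K_1\cdots K_n={}&K_1K_2^{\rm low}\cdots K_{n-1}^{\rm low}K_n\\
&+\sum_{i=2}^{n-1}\ \sum_{(i,Q,Q')\text{ high}}K_1K_2^{\rm low}\cdots K_{i-1}^{\rm low}\,K_i^{Q,Q'}\,K_{i+1}\cdots K_n .
\end{aligned}
\end{equation}
Proposition~\ref{pr:D} gives $\omega=o(\delta D)$. In particular $K_i^{\rm low}\le e^{-D/4}\rho_t$ by \eqref{eq:osc}. On $\mathcal H_T$, the ratio of the first term in \eqref{eq:split} to $Z(0,x;T,y)$ is therefore at most
\[
\exp\big\{CH(T)\log^2T-(n-2)D/4\big\}.
\]
This is negligible, since $H(T)\le CHn^{2/3}$ and $D\ge Ht^{-o(1)}$.

Each of the other terms has the form $\iint_{Q\times Q'}f(z)K_i(z,z')f'(z')\dd z\dd z'$. By \eqref{eq:osc}, the non-negative functions $f$ and $f'$ vary by at most a factor $e^\omega$ on $Q$ and on $Q'$. Replace $K_i$ here by the kernel $F$ of Proposition~\ref{pr:det}. By Proposition~\ref{pr:BK}, the relative change of the term is at most $6k\,e^{2\omega-\delta D/6}$, which is negligible. After the replacement the term has rank less than $k$ as a kernel in $(x,y)$. There are at most $Cn^{21}$ terms and they are non-negative. Hence their sum has been approximated, with negligible relative error, by a kernel of rank at most $Cn^{21}k\le T^{22\eps}$. This proves Theorem~\ref{thm:rank}.

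\subsection{Proof of Proposition~\ref{pr:D}}\label{ss:D}
The upper bound is in Lemma~\ref{le:exp}. For the lower bound we show that $a_t$ fluctuates on the scale $H$, and that a small $D$ would force these fluctuations to be the same at distant points.

By \eqref{eq:lower} with $s=\tau$, together with \eqref{eq:H} and $D(\tau)\le C/m$, we have $\E e^{ma_t}\ge c(\tau/t)e^{t/\tau}$. Choose $n_0$ so that this is at least $4$. By \eqref{eq:good}, $\E e^{2ma_t}\le e^{g(2m)t}\le C$. The Paley--Zygmund inequality gives $\Prob(a_t\ge H\log2)\ge c$. Since $\E a_t\le0$, it follows that
\begin{equation}\label{eq:varlow}
\Var\, a_t\ge cH^2 .
\end{equation}

Write $\alpha(x)=a(0,x;t,x)$ and $D'=D+\log t\le CH$. We have $\max\{\alpha(0),\alpha(x)\}\le M_{t,t}+4|x|^2/t$. So by Lemma~\ref{le:sup},
\[
\E|\alpha(x)-\alpha(0)|=2\E\max\{\alpha(0),\alpha(x)\}+2D\le C\big(D'+|x|^2/t\big).
\]
Fix $\eta>0$ and let $y=3t^\eta L(t)e_1$. Going from $0$ to $y$ in steps of length at most $(tD')^{1/2}$, we get $\E|\alpha(y)-\alpha(0)|\le Ct^\eta(HD')^{1/2}$. Interpolation with the fourth moment, which is at most $CH^4$, gives
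\begin{equation}\label{eq:close}
\E|\alpha(y)-\alpha(0)|^2\le CH^2\big(t^{2\eta}D'/H\big)^{1/3}.
\end{equation}

Apply \eqref{eq:tilt} with the four coordinate vectors of length $L(t)/t$, and use Lemma~\ref{le:exp}. For the polymer from $(0,0)$ to $(t,0)$, this gives $\E\la\1\{|X_r|_\infty\ge t^\eta L(t)\}\ra\le t^{-2}$ for all $r\le t$, once $t$ is large. Since $V$ has compact support, \eqref{eq:CO} shows that $\Cov(\alpha(0),\alpha(y))\to0$. Comparing \eqref{eq:varlow} and \eqref{eq:close}, we obtain $D'\ge cHt^{-2\eta}$. As $\eta$ is arbitrary and $H\ge ct^{1/\kappa}$, the proposition follows.

\subsection{Proof of Proposition~\ref{pr:BK}}
Fix a triple. Index two Gaussian fields by $k$-tuples of paths from $Q$ to $Q'$. The field $G_1$ is the sum of the $k$ stochastic integrals in \eqref{eq:Z}. The field $G_2$ is the same sum with an independent copy of $\xi$ for each path. Since $V\ge0$, the covariance of $G_1$ dominates that of $G_2$. Also $\Var\, G_1=kV(0)t+2O$ and $\Var\, G_2=kV(0)t$. So \eqref{eq:Kahane} reads
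\begin{equation}\label{eq:BK}
\E\big(e^{k\zeta}\la e^{-O}\ra\big)^{m'}\le\big(\E e^{m'\zeta}\big)^k,\qquad 0<m'\le1 .
\end{equation}

The variable $\zeta$ lies between an average and the supremum of $a$ over $Q\times Q'$, so $\E e^{c|\zeta|/H}\le C$ by Lemma~\ref{le:exp}. By \eqref{eq:osc} and Proposition~\ref{pr:D}, $\E\zeta\le-D+\omega+1\le-7D/8$. Take $m'=c'D/H^2$ with a small constant $c'$. Then
\[
\E e^{m'\zeta}\le\exp\{m'\E\zeta+Cm'^2H^2\}\le e^{-3m'D/4}.
\]
By \eqref{eq:BK} and Markov's inequality,
\[
\Prob\big(e^{k\zeta}\la e^{-O}\ra\ge e^{-kD/2}\big)\le e^{-m'kD/4}\le e^{-c\log^2T}.
\]
We take a union bound over the triples. For a high triple $e^{k\zeta}\ge e^{-kD/3}$, and the claim follows.

\subsection{Proof of Proposition~\ref{pr:det}}
Consider two steps $x\to y$ and $x'\to y'$ in the time interval $[j,j+1]$. Define their \emph{exchange weight}
\[
w=\min\Big\{1,\frac{P_j(x,y')P_j(x',y)}{P_j(x,y)P_j(x',y')}\Big\},
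\]
with $w=0$ if the denominator vanishes. Let $o=\la\int_j^{j+1}V(X_r-X'_r)\dd r\ra$ be the mean overlap of two independent polymers with these endpoints. We first show that short steps which overlap can be exchanged.

\begin{lemma}\label{le:swap}
Outside an event of negligible probability, $o\le n^{1/(2\kappa)}w+T^{-2}$ whenever $0\le j<T$, the four points lie in $B(0,T^2)$, and both steps have length at most $b$.
\end{lemma}

\begin{proof}
Let $V$ be supported in $B(0,\varrho)$. Put $z=x-x'$ and $z'=y-y'$, so that $|z-z'|\le2b$. Let $p$ be the probability that two independent \emph{Brownian} bridges with these endpoints come within distance $\varrho$. If $z\cdot z'>0$, project their difference on the direction of $z$. The reflection principle gives
\[
p\le\exp\big\{-(|z|-\varrho)_+(z\cdot z'/|z|-\varrho)_+\big\}.
\]
If $|z|>4b$, this is at most $e^{-b^2}$, which is negligible. If $|z|\le4b$, then whatever the sign of $z\cdot z'$,
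\[
p\le e^{10\varrho b}\min\{1,e^{-z\cdot z'}\}.
\]
The ratio of heat kernels in the definition of $w$ is exactly $e^{-z\cdot z'}$. When $|z|\le 4b$, the remaining factors in that ratio are at least $T^{-o(1)}$ on $\mathcal G_T$. So either $p\le T^{-6}$ or $p\le T^{o(1)}w$.

Let $q=30\kappa/\eps$. The $q$-th moment of the density of a unit-time polymer with respect to the Brownian bridge is $C_qe^{a^{(q)}-qa}$, where $a^{(q)}$ is the field $a$ for the noise strength $q\beta$. On $\mathcal G_T$ and its analogue for $q\beta$, this moment is at most $T^{o(1)}$. H\"older's inequality gives $o\le T^{o(1)}p^{1-1/q}$. If $p\le T^{-6}$, this is at most $T^{-2}$. Otherwise it is at most $T^{7/q}w\le n^{1/(2\kappa)}w$.
\end{proof}

Fix a triple. For $l\ge1$ let
\[
\Delta_l=\int_{Q^l}\int_{(Q')^l}\big|\det\big[K_i(x_p,y_{p'})\big]_{p,p'\le l}\big|\dd y\dd x,\qquad\Delta_0=1 .
\]
We bound $\Delta_k$. For $k$ simultaneous steps $x_l\to y_l$, let $w_{ll'}$ be the exchange weight of steps $l$ and $l'$. The function $w_{ll'}\prod_pP_j(x_p,y_p)$ is symmetric under $y_l\leftrightarrow y_{l'}$. Hence for any bounded antisymmetric function $f$ of $(y_1,\dots,y_k)$,
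\begin{equation}\label{eq:cancel}
\int\prod_pP_j(x_p,y_p)\,f(y)\dd y=\int\prod_pP_j(x_p,y_p)\Big(1-\frac1{k^2}\sum_{l<l'}w_{ll'}\Big)f(y)\dd y .
\end{equation}
The left side is antisymmetric in $x$, so \eqref{eq:cancel} can be iterated through the block. For fixed starting points, begin with $f(y)=\1_{(Q')^k}(y)\,\mathrm{sgn}\det[K_i(x_p,y_{p'})]$. Expanding the determinant, iterating, and then using $|f|\le\1_{(Q')^k}$, we obtain
\[
\Delta_k\le k!\,\cZ^k\la W\ra,\qquad W=\prod_j\Big[\Big(1-\frac1{k^2}\sum_{l<l'}w_{ll'}(j)\Big)\prod_l\chi(X^l_{j+1}-X^l_j)\Big].
\]
Here $w_{ll'}(j)$ is the exchange weight of the steps of $X^l$ and $X^{l'}$ in $[j,j+1]$.

Let $\bar O$ be the conditional mean of $O$ given the positions at integer times. Let $\Sigma$ be the sum of all the $w_{ll'}(j)$, and let $J$ be the number of steps longer than $b$. If $W>0$, then all positions at integer times lie in $B(0,T^2)$, and Lemma~\ref{le:swap} gives
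\[
\bar O\le n^{1/(2\kappa)}\Sigma+kV(0)J+k^2tT^{-2}.
\]
On the other hand $W\le\exp\{-\Sigma/k^2-J\}$. Therefore $W\le e^{1-\delta\bar O}$. By Jensen's inequality, $\la e^{-\delta\bar O}\ra\le\la e^{-\delta O}\ra\le\la e^{-O}\ra^\delta$. We conclude that
\[
\Delta_k\le\theta^k,\qquad\text{where }\theta=3k\,\la e^{-O}\ra^{\delta/k}\cZ .
\]

It remains to pass from small minors to small rank. We use an $L^1$ version of volume sampling \cite{DRVW}. Let $l<k$ be the first index with $\Delta_{l+1}\le\theta\Delta_l$, so that $\Delta_l>0$. By averaging, there are points $x_1,\dots,x_l\in Q$ and $y_1,\dots,y_l\in Q'$ whose minor $d$ is non-zero and satisfies $\iint|d(x,y)|\dd x\dd y\le\theta|d|$. Here $d(x,y)$ is the minor with one more row $x$ and one more column $y$. By the Schur complement formula, $d(x,y)/d=K_i(x,y)-F(x,y)$ for a bounded kernel $F$ of rank at most $l$. This proves Proposition~\ref{pr:det}.

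\section{Proofs of Corollary~\ref{co:main} and Theorem~\ref{thm:main}}\label{s:main}

We keep $T$, $R$ and $n$ from Section~\ref{s:rank}, and again write $T^\eps$ for the bound on the rank.

\subsection{Proof of Corollary~\ref{co:main}}
Let $\mathcal E$ be the event that $\mathcal H_T$ occurs and that \eqref{eq:rank} holds on both $[-T,0]$ and $[0,T]$. Then $\Prob(\mathcal E^c)\le3T^{-10}$. On $\mathcal E$, insert the two approximations in the numerator of \eqref{eq:marginal}. This gives a subspace $\mathcal W$ of $L^1(B(0,R))$, of dimension $N\le T^{2\eps}$, such that for all $|x|,|y|\le R$ the density of $\mu_{x,y}$ satisfies $|\mu_{x,y}-f|\le\frac12\mu_{x,y}$ on $B(0,R)$ for some $f\in\mathcal W$.

By Auerbach's lemma, $\mathcal W$ has a basis $f_1,\dots,f_N$ of unit vectors whose coordinate functionals have norm one. Since $\|f\|_{L^1}\le\frac32$, we get $\mu_{x,y}\le2f\le3\sum_i|f_i|$ almost everywhere on $B(0,R)$. If $|x|,|y|\le R/2$, then $\mu_{x,y}$ has mass at most $T^{-10}$ outside $B(0,R)$, by Lemma~\ref{le:bridge}(i). It follows that
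\[
\psi(z):=\E\sup_{|x|,|y|\le R/2}\mu_{x,y}(B(z,K))\le4T^{-10}+\psi_1(z),
\]
where $\psi_1$ vanishes outside $B(0,R+K)$ and $\int\psi_1\le CK^2T^{2\eps}$.

For $x_0,y_0\in\R^2$, let $\Psi(x_0,y_0)$ be the expected supremum of $\mu_{x,y}(B(0,K))$ over $|x-x_0|,|y-y_0|\le R/4$. For any $|w|\le R/4$, a shear and a translation take $x_0$ and $y_0$ to $w$. They take the origin at time $0$ to $w-(x_0+y_0)/2$. Hence $\Psi(x_0,y_0)\le\psi(w-(x_0+y_0)/2)$, and averaging over $w$ gives
\[
\Psi(x_0,y_0)\le4T^{-10}+C_KT^{2\eps}R^{-2}\,\1\{|x_0+y_0|\le4R\}.
\]
Let $x_0$ and $y_0$ run over a grid of mesh $R/4$ covering $B(0,KT)$. There are at most $C_K(T/R)^4$ pairs, and at most $C_K(T/R)^2$ of them satisfy $|x_0+y_0|\le4R$. The sum of $\Psi$ over the grid is therefore at most $C_KT^{2+2\eps}R^{-4}$. The lower bounds on $R$ give (i).

For (ii), let $|y|\le R/2$ and work on $\mathcal H_T$. In the integral $\int e^{h(0,x)}Z(0,x;T,y)\dd x$, the ratio of the part $|x|>R$ to the part $|x|\le R$ is at most
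\[
C\exp\big\{2T^{c_0}+CH(T)\log^2T-R^2/16T\big\}.
\]
This is negligible, because $R^2/T=n^2H(T)$ and $H(T)\ge T^{2c_0}$. Applying \eqref{eq:rank} to the part $|x|\le R$ proves (ii), with $\mathcal V$ the span of the $v_i$.

\subsection{Proof of Theorem~\ref{thm:main}}
Take $\eps=c_0$. Fix a realization of $\xi$ such that $\mathcal G_T$ occurs for all large powers of two $T$, and such that for every integer $K$,
\begin{equation}\label{eq:liminf}
\liminf_{T=2^j\to\infty}\ \sup_{|x|,|y|\le KT}\mu_{x,y}(B(0,K))=0 .
\end{equation}
Almost every realization has these properties, by the Borel--Cantelli lemma, Corollary~\ref{co:main}(i) and Fatou's lemma. Suppose that $\Pi$ is a bi-infinite polymer for this realization.

We first show that its paths grow at most linearly. By Lemma~\ref{le:bridge}(i) and the Borel--Cantelli lemma under $\Pi$, almost every path satisfies
\[
\big|X_{T/2}-\tfrac12(X_0+X_T)\big|\le T^{4/5}\log(T+|X_0|+|X_T|)
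\]
for all large powers of two $T$. Put $v_T=1+|X_T-X_0|/T$. For $T\ge|X_0|$, the logarithm is at most $\log(3Tv_T)\le v_T\log3T$. Hence $(1-2T^{-1/5}\log3T)\,v_T\le v_{T/2}$, and so $v_T$ is bounded. The same argument applies to negative times.

Thus there is an integer $K$ such that, with $\Pi$-probability at least $\frac12$, we have $|X_0|<K$ and $|X_{\pm T}|\le KT$ for every power of two $T$. Conditioning on $(X_{-T},X_T)$ shows that the supremum in \eqref{eq:liminf} is at least $\frac12$ for every such $T$. This is a contradiction.

\appendix
\section{Proof of Lemma~\ref{le:poly}}\label{ap:poly}

Suppose, for a contradiction, that $g(m)=O(m^\kappa)$ for every $\kappa$. The plan is as follows. A polymer started from a typical point falls behind the linear growth rate. A polymer started from a typical point \emph{of a long polymer} does not, on average. So the noise ahead of a long polymer is atypical on many scales. This makes its position partly predictable, and then \eqref{eq:CO} forces a large variance. The last step is the argument of Newman and Piza \cite{NP}, which by itself gives no power of $t$ in two dimensions.

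Take $s=4$ and $m=t^{-\eta}$, with $\eta>0$ arbitrary, in \eqref{eq:basic} and \eqref{eq:rec}. Together with Lemma~\ref{le:convex}(a), this gives
\begin{equation}\label{eq:subpoly}
\|a_t\|_{L^2}+\|Y_t\|_{L^2}\le t^{o(1)}.
\end{equation}
For $z\ge0$ we have $\la z^2\ra\le(1+\log\la e^z\ra)^2$, by concavity. Using \eqref{eq:tilt} with the four coordinate vectors of length $t^{-1/2}$, we see that the free polymer of length $t$ satisfies
\begin{equation}\label{eq:diff}
\sup_{r\le t}\E\la|X_r|^2\ra\le t^{1+o(1)}.
\end{equation}
For $t\ge1$, define
\[
B(t)=1+\sup_{u\le t}\E|Y_u|,\qquad A_0(t)=B(t)+\sup_{u\le t}\E|a_u|,\qquad A(t)=\sup_{n\in[1,\infty)}\frac{A_0(nt)}{n^{1/20}} .
\]
Then $A$ is non-decreasing and $A(nt)\le n^{1/20}A(t)$ for $n\ge1$, so $A$ is continuous. Also $A(t)\le t^{o(1)}$.

\subsection*{Step 1. Repeated trials}
Waiting for a rare gain is also the basic move in \cite{JL}. Let $u\ge1$, let $n\ge1$ be an integer, and suppose that
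\begin{equation}\label{eq:trial}
\Prob\Big(\log\int e^{Y(0,x;u)}\nu(\mathrm dx)\ge y\Big)\ge\frac1n
\end{equation}
for every probability measure $\nu$. We claim that $y\le CB(nu)$. If \eqref{eq:trial} is known only for $\nu$ supported in a unit square, we claim that $y\le CB(nu)+C\log(2nu)$.

Write $B=B(nu)$, and let $E_j$ be the event $\{Y_{ju}\ge-8B\}$. In the second case, require also that the endpoint law at time $ju$ gives mass at least $(2nu)^{-C}$ to some unit square. By Markov's inequality and \eqref{eq:diff}, $\Prob(E_j)\ge\frac34$ for $0\le j<n$. Let $y'=y-8B$ in the first case, and $y'=y-8B-C\log(2nu)$ in the second. Let $j^*$ be the first $j\ge1$ with $Y_{ju}\ge y'$. By independence in time,
\[
\Prob(j^*=j+1)\ge\tfrac1n\Prob(j^*>j,E_j)\ge\tfrac1n\big(\Prob(j^*>n)-\tfrac14\big).
\]
Summing over $j<n$ gives $\Prob(j^*\le n)\ge\frac38$. By Jensen's inequality, the conditional mean of $Y_{nu}$ given the noise up to time $ju$ is at least $Y_{ju}-B$. If $y'>B$, it follows that $B\ge\E[Y_{nu};j^*\le n]\ge\frac38(y'-B)$. This proves both claims.

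Next we show that
\begin{equation}\label{eq:Blog}
B(t)\ge c\log t .
\end{equation}
Suppose first that $\lambda<0$. The integral in \eqref{eq:trial} has mean $e^{|\lambda|u}$ and second moment at most $e^{2|\lambda|u+V(0)u}$. By the Paley--Zygmund inequality, \eqref{eq:trial} holds for all $\nu$ with $y=|\lambda|u-1$ and $n=\lceil4e^{V(0)u}\rceil$. This gives \eqref{eq:Blog}.

If $\lambda=0$, It\^o's formula gives $-\E Y_t=\frac12\int_0^t\E\la V(X_r-X'_r)\ra\dd r$, where the average is over two free polymers of length $r$. By \eqref{eq:tilt}, $\E\log\la\cosh(b\cdot(X_r-X'_r))\ra=|b|^2r$. Letting $b\to0$ and using Fatou's lemma, we get $\E\la|X_r-X'_r|^2\ra\le4r$. Since $V$ is positive near the origin, the inequalities of Chebyshev and Cauchy--Schwarz give $\la V(X_r-X'_r)\ra\ge c/(1+\la|X_r-X'_r|^2\ra)$. Now \eqref{eq:Blog} follows from Jensen's inequality.

\subsection*{Step 2. Upper tails}
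For $4\le s\le t$, $n\ge2$, and $F=M_{t,s}$ or $F=N_{t,s}$, we claim that
\begin{equation}\label{eq:tail}
\Prob\big(F\ge C[B(Cnt)+A(s)]\big)\le1/n .
\end{equation}
Let $\Xi'=\log\int\rho_s(z)e^{Y(1,z;t')}\dd z$, with $t'=t-1$ or $t'=t$ respectively. By \eqref{eq:Xi}, $F\le\Xi'+C\log(nt)$ outside an event of probability $1/2n$. Suppose that $\Prob(\Xi'\ge y)\ge1/2n$. If $\nu$ is supported in $[0,1]^2$, then $\nu*\rho_{2s}\ge c\rho_s$. Jensen's inequality gives
\[
\log\int e^{Y(1-2s,x;t')}\nu(\mathrm dx)\ge\Xi'-C+\eta,
\]
where the conditional mean of $|\eta|$ given the noise after time $1$ is at most $A(2s)$. So \eqref{eq:trial} holds for measures on unit squares, at the level $y-CA(s)$, with $\lceil4n\rceil$ in place of $n$ and with $u\le3t$. Step 1 and \eqref{eq:Blog} give \eqref{eq:tail}.

\subsection*{Step 3. Comparing fixed and free endpoints}
We claim that there is $C_0\ge1$ such that
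\begin{equation}\label{eq:compare}
A_0(t)\le C_0\big[B\big(C_0t(t/s)^8\big)+A(s)\big]\qquad\text{for }4\le s\le t .
\end{equation}
It is enough to bound $\E|a_t|$ for $t\ge3s$. Put $t'=t-2s+2$. By \eqref{eq:tilt} with vectors of length $(B(t)/t)^{1/2}$, the free polymer of length $t'$ has $\E\la|X_{t'}|\ra\le C(tB(t))^{1/2}$. So with probability at least $\frac12$, we have $Y_{t'}\ge-CB(t)$ and half of the endpoint law lies in a disc of radius $C(tB(t))^{1/2}$ around the origin. On this event, $a(0,0;t',y)\ge-CB(t)$ for some $y$ in the disc. Cover the disc by $C(t/s)^2$ squares of side $(sA(s))^{1/2}$. By stationarity,
\[
\Prob\big(M_{t',s}\ge-C[B(t)+A(s)]\big)\ge p:=c(s/t)^2,
\]
where we take $c\le\frac1{10}$. Apply \eqref{eq:tail} with $n=p^{-4}$, then Lemma~\ref{le:convex}(b), and then \eqref{eq:sup2}. Since $\E|a_t|\le2\E(a_t)_-$, we obtain \eqref{eq:compare}.

\subsection*{Step 4. A typical time of a long polymer}
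Let $X$ be the free polymer of length $T$, and let $U$ be an independent uniform time in $[0,T/2]$. Write $\bP,\bE$ for the joint law of $\xi$, $X$ and $U$. Put
\[
G_t(r,x)=\log\int Z(r,x;r+t,y)\,e^{|x-y|^2/4t}\dd y\ \ge\ Y(r,x;r+t).
\]
For large $T$ and all $4\le t\le T^{1/3}$, we claim that
\begin{equation}\label{eq:palm}
\bE\,Y(U,X_U;U+t)\ge-1,\qquad \bE\,G_t(U,X_U)_+^2\le CA(t)^2 .
\end{equation}

Let $f(r)=\E\la Y(r,X_r;T)\ra$. Given $X_r=x$, the point $X_{r+t}$ has the density $Z(r,x;r+t,y)e^{Y(r+t,y;T)-Y(r,x;T)}$. So for $0\le r<r+t\le T$, Jensen's inequality gives
\begin{equation}\label{eq:gibbs}
\begin{aligned}
\E\la Y(r,X_r;r+t)\ra&\ge f(r)-f(r+t),\\
\E\la G_t(r,X_r)\ra&\ge f(r)-f(r+t)+\E\la|X_{r+t}-X_r|^2\ra/4t .
\end{aligned}
\end{equation}
The first inequality, used on $[0,r]$, shows that $f(r)\ge\E Y_T$. Also $f(r)\le\E N_{T-r,T-r}+\E\la|X_r|^2\ra/(T-r)$. By Lemma~\ref{le:sup}, \eqref{eq:subpoly} and \eqref{eq:diff}, $|f(r)|\le T^{o(1)}$ for $r\le3T/4$. Hence $\bE[f(U)-f(U+t)]\ge-tT^{-1+o(1)}\ge-1$, which proves the first claim.

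For the second we need a greedy path estimate in the spirit of \cite{CGGK}. Write $A=A(t)$ and $\ell=(tA)^{1/2}$. Fix $K\ge1$ and $r\in[0,t)$. Call $(i,z)\in\Z_{\ge0}\times\Z^2$ \emph{marked} if $G_t(r+it,x)\ge KA$ for some $x\in\ell(z+[0,1]^2)$. By \eqref{eq:tail}, $\Prob(M_{t,t}\ge KA)\le CK^{-20}$. Also $G_t(0,x)\le C+\sup_y[a(0,x;t,y)-|x-y|^2/8t]$. Summing over squares of side $\ell$ for $y$, we find that a point is marked with probability at most $C\sum_{z\in\Z^2}(K+|z|^2)^{-20}\le CK^{-19}$. Marks with different $i$ are independent.

Let $J$ be the number of times $r+it$ in $[0,T/2)$, and let $q=\lceil K^6\rceil$. Let $I(i,w)$ be the indicator that $(i,z)$ is marked for some $|z-w|\le4q$. With $w_{-1}=0$, put
\[
\Theta=\log\sum_{w_0,\dots,w_{J-1}\in q\Z^2}\exp\Big\{\sum_{i<J}\Big(I(i,w_i)-\frac{|w_i-w_{i-1}|}{2K^3}\Big)\Big\}.
\]
By independence,
\[
\E e^\Theta\le\Big[(1+Cq^2K^{-19})\sum_{z\in\Z^2}e^{-K^3|z|/2}\Big]^J,\qquad\text{so}\qquad\E\Theta\le CK^{-3}J .
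\]
Let $z_i=\lfloor X_{r+it}/\ell\rfloor$ and $z_{-1}=0$. Set $w_i=w_{i-1}$ if $|z_i-w_{i-1}|\le4q$, and otherwise let $w_i$ be a point of $q\Z^2$ nearest to $z_i$. Between two consecutive changes, $z$ moves by more than $3q$, and $w$ moves by at most twice as much as $z$. Therefore
\[
\#\{i<J:(i,z_i)\text{ is marked}\}\le\Theta+K^{-3}\sum_{i<J}|z_i-z_{i-1}| .
\]
By \eqref{eq:diff}, $\E\la|z_0|\ra\le J$. Take expectations and average over $r$. With $v=\bE|X_{U+t}-X_U|^2/\ell^2<\infty$, we obtain
\[
\bP\big(G_t(U,X_U)\ge KA\big)\le CK^{-3}(1+\sqrt v).
\]
So the first two moments of $G_t(U,X_U)_+/A$ are at most $C(1+\sqrt v)$. The second line of \eqref{eq:gibbs} now gives $v\le C(1+\sqrt v)$. Hence $v\le C$, and \eqref{eq:palm} follows.

\subsection*{Step 5. Atypical events on many scales}
Let $\Gamma=4C_0$. For large $k$, choose $t_k$ with $A(t_k)=\Gamma^k$; this is possible by \eqref{eq:Blog}. Then $k=o(\log t_k)$. Put $W_k=\log(t_{k+21}/t_k)$, and call $k$ \emph{useful} if
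\[
W_k\ge20\log(t_k/t_{k-1})+C_1,
\]
where $C_1$ is a large constant. For each large useful $k$, we construct an event of probability at most $e^{-cW_k}$ that the long polymer sees with probability at least $c$.

Choose $n\ge1$ with $A_0(nt_k)\ge\frac12n^{1/20}\Gamma^k$. If $nt_k\ge t_{k+21}$, then $\Gamma^{k+21}=A(t_{k+21})\ge\frac12e^{W_k/20}\Gamma^k$, which is impossible when $C_1$ is large. So $nt_k<t_{k+21}$, and therefore $n^{1/20}\le2\Gamma^{21}$. Apply \eqref{eq:compare} at time $nt_k$ with $s=t_{k-1}$. As $k$ is useful, we get $B(t_ke^{W_k/2})\ge\Gamma^{k-1}$. Hence there is $t^*\le t_ke^{W_k/2}$ with $\E|Y_{t^*}|\ge\Gamma^{k-2}$.

Let $j_0$ be a large constant, $s=t_{k-j_0}$ and $t=t^*-7s+1$. Since $A(t^*)\ge\Gamma^{j_0-2}A(s)$, we may assume $t^*\ge16s$. Define
\[
F_k(r,z)=\sup_y\Big[Y(r+s,y;r+t)-\frac{|y-z|^2}{8s}\Big].
\]
This variable has the law of $N_{t-s,8s}$, and it depends only on the noise in $[r+t_{k-j_0},r+t_{k+21}]$. By \eqref{eq:sup2},
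\[
\E(F_k)_-\ge\tfrac12\E|Y_{t^*}|-CA(s)\ge4c_1\Gamma^k,\qquad c_1=\tfrac1{16}\Gamma^{-2},
\]
if $j_0$ is large. By \eqref{eq:tail}, $\Prob(F_k\ge C\Gamma^{k+21})\le e^{-W_k/3}$ if $C_1$ is large. Apply Lemma~\ref{le:convex}(b) in contrapositive form, with $b=2c_1\Gamma^k$, $p'=e^{-W_k/3}$ and $p=e^{-c_2W_k}$. Here we first fix $c_2>0$ small, and then enlarge $C_1$ so that $p\le\frac1{10}$. We find that the event $E_k(r,z)=\{F_k(r,z)\ge-2c_1\Gamma^k\}$ satisfies
\begin{equation}\label{eq:rare}
\Prob(E_k(r,z))\le e^{-c_2W_k}.
\end{equation}

Fix a square grid of mesh at most $1$, so fine that $V(x-x')\ge c$ whenever $x$ and $x'$ have the same nearest grid point. Denote this point by $[x]$. Decomposing at time $r+s$ gives
\[
Y(r,x;r+t)\le G_s(r,x)+F_k(r,[x])+1 .
\]
Let $T\ge t_{k+21}^3$. By \eqref{eq:palm}, the variable $(Y(U,X_U;U+t)+c_1\Gamma^k)_+$ has mean at least $c_1\Gamma^k/2$ and second moment at most $C\Gamma^{2k+42}$. So it is positive with probability at least $2c_3$, where $c_3>0$ does not depend on $j_0$. Again by \eqref{eq:palm}, $\bP(G_s(U,X_U)+1\ge c_1\Gamma^k)\le C\Gamma^{-2j_0}\le c_3$ if $j_0$ is large. Hence
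\begin{equation}\label{eq:seen}
\bP\big(E_k(U,[X_U])\big)\ge c_3 .
\end{equation}

\subsection*{Step 6. Conclusion}
Let $k_1\to\infty$ and $T=t_{k_1+21}^3$. Summing from a fixed large index up to $k_1$, we have
\[
\sum_{k\le k_1}W_k\ge20\log t_{k_1}+\tfrac13\log T-O(1).
\]
The indices that are not useful contribute at most $20\log t_{k_1}+C_1k_1$, and $k_1=o(\log T)$. So there is a set $\mathcal K$ of useful indices $k\le k_1$, all in one residue class modulo $j_0+21$, with $W:=\sum_{k\in\mathcal K}W_k\ge c\log T$. For fixed $(r,z)$, the events $E_k(r,z)$, $k\in\mathcal K$, are independent. Let
\[
E(r,z)=\Big\{\sum_{k\in\mathcal K}W_k\1_{E_k(r,z)}\ge\tfrac12c_3W\Big\}.
\]
By \eqref{eq:rare}, $\Prob(E(r,z))\le2^{k_1}e^{-c_2c_3W/2}\le T^{-2\eta}$ for some constant $\eta>0$. By \eqref{eq:seen}, $\bP(E(U,[X_U]))\ge c_3/2$.

Let $\pi_r(z)$ be the conditional probability that $[X_r]=z$, given the noise after time $r$. By \eqref{eq:CO} and \eqref{eq:subpoly},
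\[
\int_0^T\E\sum_z\pi_r(z)^2\dd r\le C\,\Var\,Y_T\le T^{o(1)}.
\]
The event $E(r,z)$ depends only on the noise after time $r$. By \eqref{eq:diff} and the Cauchy--Schwarz inequality, for large $T$,
\[
\frac{c_3}4\le\frac2T\int_0^{T/2}\E\sum_{|z|\le T^{(1+\eta)/2}}\pi_r(z)\1_{E(r,z)}\dd r\le\big(T^{-1+o(1)}\big)^{1/2}\big(CT^{1+\eta}\,T^{-2\eta}\big)^{1/2}.
\]
The right side tends to zero. This contradiction proves Lemma~\ref{le:poly}.

\end{document}
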